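\documentclass[leqno,12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\indent\bf Proposition}
\newtheorem{lemma}[theorem]{\indent\bf Lemma}
\numberwithin{equation}{section}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[$L^p$-estimates for $\db$]{On $L^p$-estimates for the $\db$-equation on pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32W05, 32A10, 32W20.}
\keywords{H\"ormander's estimate, $L^p$-estimate, Ohsawa-Takegoshi $L^2$-extension theorem, complex Monge-Amp\`ere equation}

\begin{abstract}
We prove that H\"ormander's estimate for the equation $\db u=f$, where $f$ is a $(0,1)$-form, holds in $L^p$ for every $1\le p\le 2$. The domain is any bounded pseudoconvex domain in $\mathbb{C}^n$, and the constant is independent of the plurisubharmonic weight. This extends the one-variable theorems of Forn\ae ss-Sibony and Berndtsson to all dimensions. The range of $p$ is the best possible.
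\end{abstract}
\maketitle

\section{Introduction}
{\it H\"ormander's $L^2$-estimate} \cite{Hor} solves the equation $\db u=f$ on a pseudoconvex domain, with no assumption on the regularity of the boundary or of the plurisubharmonic weight. It is one of the basic existence theorems of several complex variables. We recall it in the following form.

\begin{theorem}[\cite{Hor}, \cite{Dem}]\label{thm:hor}
Let $\Omega\subset\mathbb{C}^n$ be a pseudoconvex domain, $\omega$ a K\"ahler form on $\Omega$, and $\Phi\in PSH(\Omega)$ with $\ddb\Phi\ge\omega$. For every $\db$-closed $(0,1)$-form $f$ there is a solution of $\db u=f$ such that
$$\int_\Omega|u|^2e^{-\Phi}d\lambda\le\int_\Omega|f|_\omega^2e^{-\Phi}d\lambda,$$
provided that the right-hand side is finite.
\end{theorem}

Here $\lambda$ is the Lebesgue measure. If $\Omega$ is bounded, it follows that
\begin{equation}\label{eq:Lp}
\Big(\int_\Omega|u|^pe^{-\varphi}d\lambda\Big)^{1/p}\le C\diam(\Omega)\Big(\int_\Omega|f|^pe^{-\varphi}d\lambda\Big)^{1/p}
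\end{equation}
can be achieved for $p=2$ and every $\varphi\in PSH(\Omega)$, where $|f|$ is the Euclidean norm.

Forn\ae ss and Sibony \cite{FS} studied for which other exponents \eqref{eq:Lp} is true. They showed that it fails for $p>2$, and that it holds for $1<p\le2$ when $n=1$. Berndtsson \cite{Be} proved it for $1\le p\le2$ when $n=1$. The case $1\le p<2$, $n\ge2$ was left open. Unweighted $L^p$-estimates are known on special classes of domains, such as strictly pseudoconvex ones \cite{Ker}, \cite{Ovr}, and $L^1$-estimates with a loss of a power of the boundary distance were obtained in \cite{BD}. The Ohsawa-Takegoshi extension theorem \cite{OT} does have an $L^p$-version for $p<2$ (see \cite{BP}, \cite{GZ}). Its proof uses the logarithm of the modulus of a previous extension as a weight. This is not available for the $\db$-equation, because $\log|u|$ and $\log|f|$ are not plurisubharmonic. To our knowledge, for $n\ge2$ the estimate \eqref{eq:Lp} was not known on general bounded pseudoconvex domains for any $p<2$, even with $\varphi=0$.

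In this paper we settle the remaining case. We deduce it from a stronger estimate, in which $f$ is measured by a metric depending on the weight. Suppose that
\begin{itemize}
\item[$(*)$] $\Omega=\{r<0\}$ is a smoothly bounded domain with a strictly plurisubharmonic defining function $r$, and $\varphi\in PSH(\Omega)\cap C^\infty(\overline\Omega)$.
\end{itemize}
By Cheng-Yau \cite[\S4]{CY}, there is a smooth strictly plurisubharmonic function $\psi$ on $\Omega$ such that $\omega:=\ddb\psi$ satisfies
\begin{equation}\label{eq:MA}
d\mu:=\frac{\omega^n}{n!}=e^{\psi-\varphi}d\lambda,
\end{equation}
the function $\psi+(n+1)\log(-r)$ is bounded, and $\omega$ is uniformly equivalent to $-\ddb\log(-r)$. In particular $\omega$ is complete, and the volumes of its unit balls have a positive lower bound. These bounds depend on $\Omega$ and $\varphi$, and we use them only qualitatively. Our result is the following.

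\begin{theorem}\label{thm:main}
For each $n\ge1$ there is a constant $C_n$ such that the following hold for $1\le p<2$.
\begin{itemize}
\item[(1)] Let $\Omega\subset\mathbb{C}^n$ be a bounded pseudoconvex domain and $\varphi\in PSH(\Omega)$. For every $\db$-closed $(0,1)$-form $f$ with $\int_\Omega|f|^pe^{-\varphi}d\lambda<+\infty$, there exists $u$ such that $\db u=f$ and
$$\Big(\int_\Omega|u|^pe^{-\varphi}d\lambda\Big)^{1/p}\le\frac{C_n\diam(\Omega)}{\sqrt{2-p}}\Big(\int_\Omega|f|^pe^{-\varphi}d\lambda\Big)^{1/p}.$$
\item[(2)] If moreover $(*)$ holds and $f$ is smooth on $\overline\Omega$, there exists a solution with
$$\Big(\int_\Omega|u|^pe^{-\varphi}d\lambda\Big)^{1/p}\le\frac{C_n}{\sqrt{2-p}}\Big(\int_\Omega|f|_\omega^pe^{-\varphi}d\lambda\Big)^{1/p},$$
where $\omega$ is given by \eqref{eq:MA}.
\end{itemize}
\end{theorem}

The estimate \eqref{eq:Lp} is false for $p<1$ (see \S\ref{sect:radial}). Hence it holds for all bounded pseudoconvex domains and all plurisubharmonic weights, with $C=C(n,p)$, exactly when $1\le p\le2$. We do not know whether the constant in (1) can be taken independent of $n$ and $p$, nor whether (1) extends to $(0,q)$-forms for all $q$.

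The proof of (2) has two steps. First, the heat flow of $\omega$ replaces $f$ by a form which is dominated by a slowly varying function. This follows the pattern of Ledoux's proof of Buser's inequality \cite{Led}. Second, we dominate that function by one which can serve as a weight in Theorem \ref{thm:hor}, and we return from $L^2$ to $L^p$ by H\"older's inequality.

The second step is the main one, and it rests on an idea of Hosono \cite{Hos}. To obtain an extension estimate depending on the weight, he adds one complex variable, constructs an auxiliary function from the weight by a homogeneous Monge-Amp\`ere equation, applies the $L^2$-extension theorem in the larger domain, and restricts to a slice. We use the same scheme, with a weighted product of $\Omega$ and a disc in place of his Hartogs domain. Deforming a weight so that it localizes an integral is an idea of Berndtsson-Lempert \cite{BL}. Plurisubharmonic functions normalized by the integral of their exponential were studied in families by Tsuji \cite{Tsu}.

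In \S\ref{sect:main} we prove Theorem \ref{thm:main}, assuming the existence of the majorants. They are constructed in \S\ref{sect:maj}. In \S\ref{sect:radial} we discuss sharpness on the unit ball.

\section{Proof of the Main Theorem}\label{sect:main}

From now on $C$ denotes positive constants depending only on $n$. Assume $(*)$. Distances $d$, balls $B(x,R)$ and the Laplacian $\Delta_g$ refer to the Riemannian metric $g=2\operatorname{Re}\sum\psi_{j\bar k}dz_j\otimes d\bar z_k$. Its volume form is $d\mu$, and $|\db b|_\omega^2=\frac12|\nabla b|_g^2$ for real functions $b$. We write $V(x):=\mu(B(x,1))$. By \eqref{eq:MA},
$$\Ric\omega=-\omega+\ddb\varphi\ge-\omega.$$
Thus the following standard facts hold with constants independent of $\Omega$ and $\varphi$.

\begin{theorem}[see \cite{Li}, \cite{LY}, \cite{Dod}, \cite{Yau}]\label{thm:ric}
On a complete K\"ahler manifold of dimension $n$ with $\Ric\omega\ge-\omega$, we have:
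\begin{itemize}
\item[(a)] $\mu(B(x,R))\le Ce^{\sqrt{2n-1}\,R}\mu(B(x,1/2))$ for all $R>0$.
\item[(b)] If $F\ge0$ is smooth and $\Delta_gF\ge-4nF$ on $B(x,2)$, then
$$\sup_{B(x,1)}F\le\frac{C}{V(x)}\int_{B(x,2)}F\,d\mu.$$
\item[(c)] Let $P_t:=e^{t\Delta_g/2}$. The kernel of $P_1$ is at most $CV(y)^{-1}e^{-2n\,d(x,y)}$.
\item[(d)] If $F_t$ is bounded and smooth for $0\le t\le1$ and $(\partial_t-\frac12\Delta_g)F_t\le0$, then $F_t\le P_tF_0$.
\item[(e)] Every bounded holomorphic function $h$ satisfies $|dh|_\omega\le C\sup|h|$.
\end{itemize}
\end{theorem}

These are, in order, the Bishop-Gromov inequality, the mean-value inequality, a weak form of the Gaussian bound of Li-Yau, the parabolic maximum principle, and Yau's Schwarz lemma.

\begin{proof}[Proof of Theorem \ref{thm:main} (1), assuming (2).]
Under $(*)$, applying (e) to affine functions gives $|f|_\omega\le C\diam(\Omega)|f|$. So (1) holds if $(*)$ holds and $f$ is smooth on $\overline\Omega$.

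In general, exhaust $\Omega$ by smoothly bounded strictly pseudoconvex domains $\Omega_j\Subset\Omega$, and take smooth plurisubharmonic functions $\varphi_j$ near $\overline\Omega_j$ decreasing to $\varphi$. Since $f\in L^p_{loc}$, convolution gives smooth $\db$-closed forms $f_j$ near $\overline\Omega_j$ with
$$\int_{\Omega_j}|f_j-f|^p(1+e^{-\varphi_j})d\lambda\to0.$$
Let $u_j$ be the solution obtained above for $(\Omega_j,\varphi_j,f_j)$. The sequence $u_j$ is bounded in $L^1_{loc}$. For $\xi\in C_c^\infty(\Omega)$ and large $j$, the function $\xi u_j$ is the convolution of $\xi f_j+u_j\db\xi$ with the Bochner-Martinelli kernel, which is locally integrable. Therefore $\{u_j\}$ is relatively compact in $L^1_{loc}$. A subsequence converges in $L^1_{loc}$ and almost everywhere to a solution of $\db u=f$, and Fatou's lemma gives the estimate.
\end{proof}

For the rest of this section and in \S\ref{sect:maj}, we assume $(*)$. Put
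$$k:=\frac2p\in(1,2],\qquad\kappa:=k-1,\qquad\delta:=\frac1{8n^2}.$$
Let $L$ be the trivial line bundle with the metric $e^{-k\psi}$. For an $L$-valued form $s$ we write $|s|_L^2:=|s|_\omega^2e^{-k\psi}$, and $\|s\|_q$ denotes the norm of $|s|_L$ in $L^q(\mu)$. By \eqref{eq:MA},
\begin{equation}\label{eq:norm}
\|s\|_p^p=\int_\Omega|s|_\omega^pe^{-\varphi}d\lambda.
\end{equation}
The curvature of $L$ is $k\omega$, however large $\ddb\varphi$ may be. This makes the next lemma uniform.

\begin{lemma}\label{lem:heat}
Let $f\not\equiv0$ be a $\db$-closed $(0,1)$-form, smooth on $\overline\Omega$. Then $f=\db u_0+f_1$, where
$$\|u_0\|_p\le C\|f\|_p,\qquad|f_1|_L^p\le Ce^\ell,\qquad\int_\Omega e^\ell d\mu\le C\|f\|_p^p$$
for some function $\ell$ which is bounded above and $2n$-Lipschitz with respect to $d$.
\end{lemma}

\begin{proof}
Let $\Box=\db\,\db^*+\db^*\db$ act on $L$-valued forms. Since $\omega$ is complete, $\Box$ is essentially self-adjoint and $e^{-t\Box}$ commutes with $\db$. The Bochner-Kodaira formula reads $\Box=\frac12\nabla^*\nabla+E$, where
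$$E=-\frac{nk}2\ \text{ on sections},\qquad E=k-\frac{nk}2+\frac12\Ric\ \text{ on $(0,1)$-forms}.$$
In both cases $E\ge-n$. By semigroup domination (the Kato-Simon inequality, see \cite{Gun}),
\begin{equation}\label{eq:dom}
|e^{-t\Box}s|_L\le e^{nt}P_t|s|_L
\end{equation}
for square integrable sections and $(0,1)$-forms $s$.

Let $s$ be a smooth section with compact support, and put $s_t:=e^{-t\Box}s$. Both $s_t$ and $\db s_t=e^{-t\Box}\db s$ solve the heat equation, and $|\db s_t|_L\le|\nabla s_t|_L$. Hence
\begin{align*}
(\partial_t-\tfrac12\Delta_g)|s_t|_L^2&\le2n|s_t|_L^2-|\db s_t|_L^2,\\
(\partial_t-\tfrac12\Delta_g)|\db s_t|_L^2&\le2n|\db s_t|_L^2.
\end{align*}
So $e^{-2nt}(|s_t|_L^2+t|\db s_t|_L^2)$ is a subsolution. It is bounded by \eqref{eq:dom}, and (d) gives $t|\db s_t|_L^2\le e^{2n}P_t(|s|_L^2)$ for $t\le1$. As $P_t$ is a contraction of $L^{q/2}(\mu)$, we get
\begin{equation}\label{eq:grad}
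\|\db e^{-t\Box}s\|_q\le e^nt^{-1/2}\|s\|_q\qquad(2\le q\le\infty,\ 0<t\le1).
\end{equation}

We have $\|f\|_2^2=\int|f|_\omega^2e^{-\kappa\psi-\varphi}d\lambda<\infty$. Define
$$f_1:=e^{-\Box}f,\qquad u_0:=\int_0^1\db^*e^{-t\Box}f\,dt.$$
The integral converges in $L^2$. Since $e^{-t\Box}f$ is $\db$-closed, $\db u_0=f-f_1$. The exponent conjugate to $p$ lies in $[2,\infty]$. Thus \eqref{eq:grad} gives $\|\db^*e^{-t\Box}f\|_p\le e^nt^{-1/2}\|f\|_p$ by duality, and so $\|u_0\|_p\le C\|f\|_p$.

Finally, define $\ell$ by
$$e^{\ell(x)}:=\int_\Omega e^{-2n\,d(x,y)}\,\frac{|f(y)|_L^p}{V(y)}\,d\mu(y).$$
It is $2n$-Lipschitz, and it is bounded above because $\inf V>0$. By \eqref{eq:dom}, Jensen's inequality and (c), we have $|f_1|_L^p\le CP_1(|f|_L^p)\le Ce^\ell$. Since $2n>\sqrt{2n-1}$, (a) gives $\int e^{-2n\,d(x,y)}d\mu(x)\le CV(y)$. The bound for $\int e^\ell d\mu$ follows from Fubini's theorem.
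\end{proof}

We have no control of $\ddb\ell$, so $\ell$ cannot be used as a weight in Theorem \ref{thm:hor}. For an open set $D\subset\Omega$, let
$$\mathcal{P}(D):=\{v:\ v+(1+\delta)\psi\in PSH(D)\}.$$
The following proposition is proved in \S\ref{sect:maj}.

\begin{proposition}\label{prop:maj}
Let $\ell$ be a $2n$-Lipschitz function on $(\Omega,d)$ with $e^\ell\in L^1(\mu)$. Then there exists $v\in\mathcal{P}(\Omega)$ such that $v\ge\ell$ and $\int_\Omega e^vd\mu\le C\int_\Omega e^\ell d\mu$.
\end{proposition}

To compensate for the extra term $\delta\psi$, we mix $v$ with a small multiple of $\ell$. This is allowed by an argument of Berndtsson-Charpentier \cite{BC}, which we recall.

\begin{lemma}\label{lem:twist}
Let $a>0$ and $\Phi-a\psi\in PSH(\Omega)$. Let $b$ be locally Lipschitz and bounded below, with $|\db b|_\omega^2\le a$. Then for every $\db$-closed $(0,1)$-form $f$ there is a solution of $\db u=f$ with
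$$\int_\Omega|u|^2e^{b-\Phi}d\lambda\le\frac4a\int_\Omega|f|_\omega^2e^{b-\Phi}d\lambda,$$
provided that the right-hand side is finite.
\end{lemma}

\begin{proof}
Replacing $b$ by $\min(b,N)$ and taking a weak limit as $N\to\infty$, we may assume that $b$ is bounded. By Theorem \ref{thm:hor} there is a solution in $L^2(e^{b/2-\Phi})$. Let $u$ be the minimal one. Then $ue^{b/2}$ is orthogonal to the holomorphic functions in $L^2(e^{-\Phi})$, so it is the minimal solution in that space for the form $(f+\frac12u\db b)e^{b/2}$. With norms taken in $L^2(e^{b-\Phi})$, Theorem \ref{thm:hor} gives
$$\|u\|\le a^{-1/2}\|f+\tfrac12u\db b\|\le a^{-1/2}\|f\|+\tfrac12\|u\|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2).]
We may assume $f\not\equiv0$. Take $u_0$, $f_1$ and $\ell$ from Lemma \ref{lem:heat}, and $v$ from Proposition \ref{prop:maj}. Define
$$\rho:=e^{(1-2\delta)v+2\delta\ell},\qquad\Phi:=\varphi+\kappa\big(\psi+(1-2\delta)v\big),\qquad b:=-2\delta\kappa\ell.$$
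Then $e^\ell\le\rho\le e^v$, and $e^{b-\Phi}d\lambda=e^{-k\psi}\rho^{-\kappa}d\mu$. Since $1-(1-2\delta)(1+\delta)\ge\delta$, the function $\Phi-\kappa\delta\psi$ is plurisubharmonic. Moreover $b$ is bounded below, and
$$|\db b|_\omega^2\le\tfrac12(2\delta\kappa)^2(2n)^2=\kappa^2\delta\le\kappa\delta.$$
We apply Lemma \ref{lem:twist} to $f_1$ with $a=\kappa\delta$. As $|f_1|_L^2\rho^{-\kappa}\le Ce^{k\ell-\kappa\ell}=Ce^\ell$, we obtain $u_1$ with $\db u_1=f_1$ and
$$\int_\Omega|u_1|_L^2\rho^{-\kappa}d\mu\le\frac C\kappa\int_\Omega e^\ell d\mu\le\frac C\kappa\|f\|_p^p.$$
Since $\kappa p/2=1-p/2$, H\"older's inequality yields
$$\|u_1\|_p^p\le\Big(\int_\Omega|u_1|_L^2\rho^{-\kappa}d\mu\Big)^{p/2}\Big(\int_\Omega\rho\,d\mu\Big)^{1-p/2}\le C\kappa^{-p/2}\|f\|_p^p.$$
We have $\kappa\ge(2-p)/2$. By \eqref{eq:norm}, $u:=u_0+u_1$ is the required solution.
\end{proof}

\section{Plurisubharmonic majorants}\label{sect:maj}

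Fix $x\in\Omega$, and write $B_R:=B(x,R)$ and $V:=V(x)$. Proposition \ref{prop:maj} is obtained by adding up the following peak functions.

\begin{proposition}\label{prop:peak}
There exists $v\in\mathcal{P}(\Omega)$ such that $v\ge0$ on $B_1$ and $\int_\Omega e^vd\mu\le CV$.
\end{proposition}

The function $v$ has to decrease away from $x$ fast enough to overcome the growth of the volume. Functions which {\it increase} away from $x$ are easier to find, and we construct them first by a homogeneous Monge-Amp\`ere equation. The extension theorem will then convert them into $v$. We use the following results of Bedford-Taylor.

\begin{theorem}[\cite{BT1}, \cite{BT2}]\label{thm:BT}
Let $U$ and $U'$ be locally bounded plurisubharmonic functions on $\Omega$.
\begin{itemize}
\item[(i)] If $\liminf_{z\to\partial\Omega}(U-U')\ge0$, then $\int_{\{U<U'\}}(\ddb U')^n\le\int_{\{U<U'\}}(\ddb U)^n$.
\item[(ii)] If $U$ is the largest plurisubharmonic minorant of a continuous function $\theta$, then $(\ddb U)^n=0$ on $\{U<\theta\}$.
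\item[(iii)] If plurisubharmonic functions $U_j$ decrease to $U$ on an open set, then $(\ddb U_j)^n\to(\ddb U)^n$ weakly on that set.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:env}
For each $H\ge1$ there exists $w_H:\Omega\to[-H,0]$ such that $\delta\psi+w_H\in PSH(\Omega)$, $w_H=-H$ on $B_2$, and
$$\mu(\{w_H<0\})\le CH^nV.$$
\end{lemma}

\begin{proof}
Take a continuous function $0\le\eta\le1$ with $\eta=1$ on $B_2$ and $\eta=0$ outside $B_3$. Let $U$ be the largest plurisubharmonic minorant of $\delta\psi-H\eta$, and put $w_H:=U-\delta\psi$. The functions $\delta\psi-H$ and $\delta\psi+Ar$, with $A$ large, are minorants. Hence $-H\le w_H\le0$, $w_H=-H$ on $B_2$, and $w_H\to0$ at $\partial\Omega$. By (ii), $(\ddb U)^n=0$ on $\{w_H<0\}\setminus\overline{B_3}$. Thus (i) gives
\begin{equation}\label{eq:comp}
\delta^nn!\,\mu(\{w_H<0\})\le\int_{B_4}(\ddb U)^n.
\end{equation}

We bound the right-hand side by a Chern-Levine-Nirenberg argument that uses only first derivatives of the cut-off functions. By convolution and (iii), we may assume that $U$ is smooth near $\overline{B_{n+4}}$ and that $y:=U-\delta\psi+H$ takes values in $[0,2H]$ there. Note that $\ddb y\ge-\omega$. Let $T$ be a smooth closed positive $(n-1,n-1)$-form near $\overline{B_{n+4}}$, and let $R\le n+3$. Take $\xi\in C_c^\infty(B_{R+1})$ with $0\le\xi\le1$, $\xi=1$ on $B_R$, and $i\partial\xi\wedge\db\xi\le\omega$. Set
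$$M:=\int_{B_{R+1}}\omega\wedge T,\qquad I:=\int\xi^2\,i\partial y\wedge\db y\wedge T.$$
By Stokes' theorem and the Cauchy-Schwarz inequality,
$$I=-\int\xi^2y\,\ddb y\wedge T-2\int\xi y\,i\partial\xi\wedge\db y\wedge T\le2HM+4H\sqrt{MI}.$$
It follows that $\sqrt I\le5H\sqrt M$. In the same way,
$$\int_{B_R}\ddb U\wedge T\le M+\int\xi^2\,\ddb y\wedge T\le M+2\sqrt{MI}\le11HM.$$
Using this with $T=(\ddb U)^{n-j}\wedge\omega^{j-1}$ and $R=j+3$ for $j=1,\dots,n$, we get
$$\int_{B_4}(\ddb U)^n\le(11H)^n\int_{B_{n+4}}\omega^n.$$
The lemma now follows from \eqref{eq:comp} and Theorem \ref{thm:ric} (a).
\end{proof}

Let $\Delta\subset\mathbb{C}$ be the unit disc. We need two cases of the $L^2$-extension theorem.

\begin{theorem}[\cite{OT}, \cite{Blo}, \cite{GZ}]\label{thm:OT}
Let $D\subset\mathbb{C}^n$ be a bounded pseudoconvex domain.
\begin{itemize}
\item[(i)] For $\chi\in PSH(D)$ and $y\in D$, there is $h\in\mathcal{O}(D)$ with $|h(y)|^2=e^{\chi(y)}$ and $\int_D|h|^2e^{-\chi}d\lambda\le C_D$, where $C_D$ depends only on $D$.
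\item[(ii)] For $\Psi\in PSH(D\times\Delta)$, every $h\in\mathcal{O}(D)$ has an extension $\widetilde h\in\mathcal{O}(D\times\Delta)$ with $\widetilde h(\cdot,0)=h$ and
$$\int_{D\times\Delta}|\widetilde h|^2e^{-\Psi}d\lambda\le\pi\int_D|h|^2e^{-\Psi(\cdot,0)}d\lambda.$$
\end{itemize}
\end{theorem}

They yield an extension statement for plurisubharmonic functions. The iteration in its proof is due to Berndtsson-P\u aun \cite{BP}.

\begin{lemma}\label{lem:ext}
Let $D$ be as above, let $\chi\in PSH(D)$ and $\Psi\in PSH(D\times\Delta)$ be bounded, and let $S\subset D$ be a nonempty finite set. Then there exists $X\in PSH(D\times\Delta)$ such that $X(y,0)\ge\chi(y)-1$ for $y\in S$ and
$$\int_{D\times\Delta}e^{X-\Psi}d\lambda\le4\pi\int_De^{\chi-\Psi(\cdot,0)}d\lambda.$$
\end{lemma}

\begin{proof}
Let $m$ be a large integer. For $y\in S$, take $h_y$ from Theorem \ref{thm:OT} (i) with the weight $m\chi$. Consider $h=\sum_{y\in S}c_yh_y$, where the $c_y$ are independent and uniformly distributed in $\Delta$. For each $y\in S$, the probability that $|h(y)|<\varepsilon|h_y(y)|$ is at most $\varepsilon^2$. With $\varepsilon=1/(2|S|)$, we can therefore choose the $c_y$ so that
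$$|h(y)|^2\ge\varepsilon^2e^{m\chi(y)}\quad(y\in S),\qquad\int_D|h|^2e^{-m\chi}d\lambda\le|S|^2C_D.$$
The measure $d\sigma:=e^{\chi-\Psi(\cdot,0)}d\lambda$ has bounded density. By H\"older's inequality,
$$A:=\int_D|h|^{2/m}e^{-\Psi(\cdot,0)}d\lambda\le\Big(\int_D|h|^2e^{-m\chi}d\sigma\Big)^{1/m}\sigma(D)^{1-1/m}.$$
Fix $m$ so large that $A\le2\sigma(D)$ and $\frac2m\log\varepsilon\ge-1$.

We construct extensions $h_j$ of $h$ to $D\times\Delta$, and write $A_j:=\int|h_j|^{2/m}e^{-\Psi}d\lambda$. Start with $h_0(z,\tau):=h(z)$. Then $A_0<\infty$, since $\Psi$ is bounded. Let $h_{j+1}$ be given by Theorem \ref{thm:OT} (ii) with the weight $\Psi+(1-\frac1m)\log|h_j|^2$, so that
$$\int_{D\times\Delta}|h_{j+1}|^2|h_j|^{-2+2/m}e^{-\Psi}d\lambda\le\pi A.$$
H\"older's inequality gives $A_{j+1}\le(\pi A)^{1/m}A_j^{1-1/m}$. Hence $A_j\le2\pi A$ for some $j$, and we take $X:=\frac2m\log|h_j|$.
\end{proof}

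\begin{proof}[Proof of Proposition \ref{prop:peak}.]
Take a pseudoconvex domain $D$ with $\overline{B_2}\subset D\Subset\Omega$, a nonempty finite set $S\subset B_1$, and an integer $N\ge1$ with $e^{-N/3}\mu(D)\le V$. On $D\times\Delta$ we define
$$G(z,\tau):=\max\Big\{0,\ \max_{H=1,\dots,N}\Big(w_H(z)+H\,\frac{1+2\operatorname{Re}\tau}3\Big)\Big\}.$$
By Lemma \ref{lem:env}, the function $\Psi:=\varphi+\delta\psi+G$ is bounded and plurisubharmonic on $D\times\Delta$. Let $\Delta':=\{|\tau+3/4|<1/8\}$. The factor $(1+2\operatorname{Re}\tau)/3$ is less than $1$ on $\Delta$ and negative on $\Delta'$. Therefore
\begin{equation}\label{eq:zero}
G=0\quad\text{on }(B_2\times\Delta)\cup(D\times\Delta').
\end{equation}
On the central slice we have $\{G(\cdot,0)<H/3\}\subset\{w_H<0\}$ for $H=1,\dots,N$. Thus
$$\int_De^{-G(\cdot,0)}d\mu\le\sum_{H=1}^Ne^{-(H-1)/3}\,CH^nV+e^{-N/3}\mu(D)\le CV.$$

Apply Lemma \ref{lem:ext} with $\chi:=(1+\delta)\psi$, and put $v_\tau:=X(\cdot,\tau)-\chi$. For almost every $\tau$ this function is not identically $-\infty$, and it belongs to $\mathcal{P}(D)$. Since $e^{\chi-\Psi(\cdot,\tau)}d\lambda=e^{-G(\cdot,\tau)}d\mu$ by \eqref{eq:MA}, we have
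\begin{equation}\label{eq:ext}
v_0\ge-1\ \text{ on }S,\qquad\int_\Delta\int_De^{v_\tau-G(\cdot,\tau)}d\mu\,d\lambda(\tau)\le CV.
\end{equation}
Consider the average
$$v':=\frac1{\lambda(\Delta')}\int_{\Delta'}v_\tau\,d\lambda(\tau)\in\mathcal{P}(D).$$
By Jensen's inequality, \eqref{eq:zero} and \eqref{eq:ext}, it satisfies $\int_De^{v'}d\mu\le CV$.

We claim that $v'\ge-C$ on $S$. A smooth $v\in\mathcal{P}(B_2)$ satisfies $\Delta_ge^v\ge-4ne^v$. After approximating $X(\cdot,\tau)$ from above by convolution, we can therefore apply Theorem \ref{thm:ric} (b) to $e^{v_\tau}$. By \eqref{eq:zero} and \eqref{eq:ext}, for $y\in S$,
$$\int_\Delta e^{v_\tau(y)}d\lambda(\tau)\le\frac CV\int_\Delta\int_{B_2}e^{v_\tau}d\mu\,d\lambda(\tau)\le C.$$
On the other hand, $\tau\mapsto v_\tau(y)$ is subharmonic, so $\int_\Delta v_\tau(y)d\lambda(\tau)\ge\pi v_0(y)\ge-\pi$. Hence
$$\int_{\Delta'}v_\tau(y)d\lambda(\tau)\ge-\pi-\int_{\Delta\setminus\Delta'}e^{v_\tau(y)}d\lambda(\tau)\ge-C,$$
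which proves the claim.

These constants do not depend on $D$ or $S$. Let $D_j$ increase to $\Omega$, let $S_j$ increase to a dense subset of $B_1$, and let $v'_j$ be the corresponding functions. They are locally uniformly bounded above by the integral estimate, and they are at least $-C$ on $S_1$. So a subsequence converges in $L^1_{loc}$ and almost everywhere to some $v\in\mathcal{P}(\Omega)$, and $v\ge\limsup v'_j$ everywhere along this subsequence. Then $v\ge-C$ on $\bigcup S_j$, and hence on $B_1$ by upper semicontinuity. Fatou's lemma gives $\int_\Omega e^vd\mu\le CV$. The function $v+C$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:maj}.]
Let $\{x_j\}$ be a maximal subset of $\Omega$ with mutual distances at least $1$. The balls $B(x_j,1)$ cover $\Omega$, and the balls $B(x_j,1/2)$ are disjoint. Let $v_j$ be given by Proposition \ref{prop:peak} at $x_j$, and set
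$$v:=2n+\log\sum_je^{\ell(x_j)+v_j}.$$
On $B(x_j,1)$ we have $v\ge2n+\ell(x_j)\ge\ell$. By Theorem \ref{thm:ric} (a),
$$\int_\Omega e^vd\mu\le C\sum_je^{\ell(x_j)}V(x_j)\le C\sum_j\int_{B(x_j,1/2)}e^\ell d\mu\le C\int_\Omega e^\ell d\mu.$$
The logarithms of the partial sums form an increasing sequence in $\mathcal{P}(\Omega)$, which is locally bounded above by this estimate. Thus the upper semicontinuous regularization of $v$ belongs to $\mathcal{P}(\Omega)$ and equals $v$ almost everywhere.
\end{proof}

\section{Radial case}\label{sect:radial}

Let $\Omega$ be the unit ball and $\varphi=0$. Then $\psi=-(n+1)\log(1-|z|^2)+\mathrm{const}$, and in Proposition \ref{prop:peak} with $x=0$ we may take $v=-\psi+\mathrm{const}$. For $f=\sum f_jd\bar z_j$,
$$|f|_\omega^2=\frac{1-|z|^2}{n+1}\Big(|f|^2-\Big|\sum_jf_j\bar z_j\Big|^2\Big).$$
So Theorem \ref{thm:main} (2) gains the factor $1-|z|^2$ in the normal direction and its square root in the complex tangential directions, as one expects from the classical integral formulas. We check that this gain and the lower limit for $p$ cannot be improved.

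\begin{proposition}
Let $\Omega$ be the unit ball and $\varphi=0$.
\begin{itemize}
\item[(1)] If $\varepsilon(z)\ge0$ is continuous and tends to $0$ at $\partial\Omega$, then Theorem \ref{thm:main} (2) fails, with any constant, when $|f|_\omega$ is replaced by $\varepsilon|f|_\omega$.
\item[(2)] If $0<p<1$, there is no constant for which \eqref{eq:Lp} holds for all smooth $\db$-closed $f$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $A^p$ be the closed subspace of holomorphic functions in $L^p(\Omega)$.

(1) Take $0\not\equiv u\in C_c^\infty(\Omega)$. For an automorphism $\gamma$ of $\Omega$, put $u_\gamma:=(u\circ\gamma)(\det\gamma')^{2/p}$. The distance from $u_\gamma$ to $A^p$ is positive and independent of $\gamma$. The integral $\int|\db u_\gamma|_\omega^pd\lambda$ is also independent of $\gamma$, because $\omega$ is invariant. When the support of $u_\gamma$ tends to $\partial\Omega$, we have $\int\varepsilon^p|\db u_\gamma|_\omega^pd\lambda\to0$.

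(2) Let $\theta$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put $u_t:=\theta(\operatorname{Re}z_1/t)$. Then $\int_\Omega|\db u_t|^pd\lambda=O(t^{1-p})\to0$ as $t\downarrow0$. If \eqref{eq:Lp} held, the limit of $u_t$ in $L^p$ would belong to $A^p$. But this limit is the characteristic function of a half ball.
\end{proof}

\end{document}
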